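\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Homogeneous $ANR$-compacta without disjoint disks]
{The Hilbert cube is not the only infinite-dimensional homogeneous $AR$-compactum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an infinite-dimensional homogeneous metric $AR$-compactum which is not homeomorphic to the Hilbert cube. This answers a question from West's list of problems and disproves the infinite-dimensional analogue of the Bing-Borsuk conjecture. More generally, every finite connected complex is homotopy equivalent to an infinite-dimensional homogeneous $ANR$-compactum which does not have the disjoint disks property, although all of its points are $Z$-sets.
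\end{abstract}
\maketitle

\section{Introduction}

The problems of Bing and Borsuk \cite{bb} ask how far homogeneity forces an $ANR$-compactum to be a manifold. In infinite dimensions the model space is the Hilbert cube $Q$, which is homogeneous by Keller's theorem. The corresponding problem is whether every infinite-dimensional homogeneous $ANR$-compactum is a $Q$-manifold. For absolute retracts it appears in West's list \cite{w} and in the surveys \cite[Question 5.5]{v2} and \cite[Question 3.9]{v3} in the following form: is $Q$ the only non-degenerate homogeneous $AR$-compactum? In this paper both questions are answered in the negative.

All compacta below are metrizable. A compactum $X$ has the {\em disjoint disks property} if any two maps $\mathbb B^2\to X$ can be approximated arbitrarily closely by maps with disjoint images. Every $Q$-manifold has this property. A point $x\in X$ is a {\em $Z$-set} if $\id_X$ can be approximated by maps into $X\setminus\{x\}$.

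\begin{thm}
For every finite connected complex $L$ there is an infinite-dimensional homogeneous $ANR$-compactum $X$, homotopy equivalent to $L$, such that:
\begin{itemize}
\item[(1)] every point of $X$ is a $Z$-set;
\item[(2)] $X$ does not have the disjoint disks property. In particular, $X$ is not a $Q$-manifold.
\end{itemize}
\end{thm}

Taking $L$ to be a point, we obtain:

\begin{cor}
There is an infinite-dimensional homogeneous $AR$-compactum which is not homeomorphic to $Q$.
\end{cor}

In finite dimensions homogeneity is known to impose much of the local homological structure of $\mathbb R^n$, see \cite{br} and \cite{v1}. By condition (1), our spaces have trivial local homology groups, exactly as $Q$ does. Moreover, $X\times Q$ is a $Q$-manifold by Edwards' theorem \cite{ch}. So, what fails is a general position property required in Toru\'nczyk's characterization of $Q$-manifolds \cite{t}. The counterexamples to the Bing-Borsuk conjecture announced by Bryant and Ferry are of a different kind: they are finite-dimensional and do have the disjoint disks property, see \cite[Section 2]{v3}. Our spaces are infinite-dimensional, and we do not settle the finite-dimensional questions discussed in \cite{v1}.

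The closest earlier examples are the factors of $Q$ different from $Q$ constructed by Daverman-Walsh \cite{dw2} and Singh \cite{s}; these constructions do not provide homogeneity. The use of acyclic, non-simply connected complexes to force singular disks to be large is due to Daverman and Walsh \cite{dw1}. The replacement of simplices by acyclic complexes comes from Kan and Thurston \cite{kt}, and Lemma 2.2 is a variant of the lifting arguments of Hausmann and Vogel \cite{hv}. We obtain homeomorphisms by amalgamation, as in the projective Fra\"iss\'e theory of \cite{is} and \cite{ps}, and from almost commutative diagrams, as in \cite{m}.

The new ingredient is the class of {\em tight maps} of polyhedra, introduced in Section 2. Roughly speaking, a map is tight if it does not help to separate disks. In Section 3 we show that tight maps are flexible enough to move points and that they can be amalgamated. Theorem 1.1 is proved in Section 4.

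\section{Tight maps}

Unless stated otherwise, complexes are finite and simplicial. We write $V(K)$ for the vertex set of $K$, $K^{(1)}$ for its $1$-skeleton, and $K[S]$ for the full subcomplex spanned by $S\subset V(K)$. Simplices are closed, and acyclicity refers to reduced integral homology.

A map $\pi:K'\to K$ is {\em linear} if it maps each simplex affinely into a simplex. For $u\in V(K')$, let $\supp u$ be the vertex set of the smallest simplex containing $\pi(u)$. For $S\subset V(K')$ put
$$\pi_+S=\bigcup_{u\in S}\supp u,\qquad \pi_-S=V(K)\setminus\pi_+(V(K')\setminus S).$$
Then $\pi^{-1}K[\pi_-S]\subset K'[S]$, and $(\pi\pi')_\pm=\pi_\pm\pi'_\pm$.

A linear map $\pi$ is {\em admissible} if $\pi^{-1}(\tau)$ is contractible for every simplex $\tau$. Such a map is onto and is a homotopy equivalence over every subcomplex. Recall that a $PL$ map of compact polyhedra with contractible point-inverses is a homotopy equivalence over every subpolyhedron. So, a linear map with contractible point-inverses is admissible.

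The {\em product} of complexes is the complex whose vertices are tuples of vertices, and whose simplices are the sets projecting to a simplex in each factor. Its natural map onto the topological product has convex point-inverses. Therefore, for unions of products of subcomplexes, contractibility and admissibility of projections can be checked in the topological product.

A {\em local system} is a principal bundle with a discrete structure group. We say that a local system $\lambda'$ {\em agrees with $\lambda$ over $A$} if its group contains the group of $\lambda$, and the two become isomorphic over $A$ after extending the group of $\lambda$. A local system on a subcomplex can always be extended over additional vertices and edges.

An admissible map $\pi:K'\to K$ of connected complexes is called {\em tight} if for all disjoint $S_1,S_2\subset V(K')$ there are disjoint $T_1,T_2\subset V(K)$ such that, for $i=1,2$:
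\begin{itemize}
\item[(T1)] $\pi_-S_i\subset T_i\subset\pi_+S_i$;
\item[(T2)] for every local system $\lambda$ on $K[T_i]$ there is a local system on $K'[S_i]$ which agrees with $\pi^*\lambda$ over $\pi^{-1}K[\pi_-S_i]$.
\end{itemize}

\begin{lem}
Identity maps and compositions of tight maps are tight. If $K^+$ is obtained from a connected complex $K$ by attaching a simplex at each vertex, then the map $K^+\to K$ collapsing these simplices is tight.
\end{lem}

\begin{proof}
The case of the identity is obvious. Let $\pi':K''\to K'$ and $\pi:K'\to K$ be tight. Their composition is admissible. Given $S_i\subset V(K'')$, choose $T_i'\subset V(K')$ for $S_i$, and then $T_i\subset V(K)$ for $T_i'$. Condition (T1) follows from $(\pi\pi')_\pm=\pi_\pm\pi'_\pm$. For (T2), apply (T2) twice and note that $\pi^{-1}K[\pi_-\pi'_-S_i]$ lies in both $\pi^{-1}K[\pi_-T_i']$ and $K'[\pi'_-S_i]$.

For $K^+$ take $T_i=S_i\cap V(K)$. Use the pullback of $\lambda$ on the components of $K^+[S_i]$ meeting $K$, and the trivial system on the other components.
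\end{proof}

\begin{lem}
Every connected complex $L$ is a subcomplex of an acyclic complex $cL$ such that each local system on $L$ agrees over $L$ with a local system on $cL$.
\end{lem}

\begin{proof}
Call an inclusion $L\subset M$ of connected complexes {\em faithful} if every homomorphism $\pi_1L\to G$ extends to a homomorphism $\pi_1M\to G'$ for some $G'\supset G$. This relation is transitive. If a faithful inclusion factors up to homotopy through a connected complex $M'$, then $L$ is faithful in the mapping cylinder of $L\to M'$.

First, $L$ has a faithful extension with perfect fundamental group. Let $H$ be the presentation complex of Higman's group \cite{hi}. It is acyclic, and $\pi_1H$ contains an element $a$ of infinite order. For each generator $\ell$ of $\pi_1L$, attach two copies of $H$ at the base point, and a $2$-cell imposing the relation $\ell=aa'$. Suppose $\ell$ is sent to $g\in G$. Then $g=(gt)t^{-1}$ in $G*\langle t\rangle$, and both factors have infinite order. Amalgamating the two copies of $\pi_1H$ along $a=gt$ and $a'=t^{-1}$, we obtain the required extension.

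Second, $L$ has a faithful extension inducing zero in reduced homology. By \cite{bdh} or \cite{kt}, there is a functor $\mathfrak a$ from groups to acyclic groups with a natural injection $G\to\mathfrak aG$. The map $L\to K(\mathfrak a\pi_1L,1)$ factors through a finite connected complex in which the reduced homology of $L$ dies. By naturality, this extension is faithful.

Hence, there are faithful inclusions $L\subset M_1\subset M_2\subset\cdots$, each inducing zero in reduced homology, with all $\pi_1M_i$ perfect. The telescope of the plus constructions $M_i^+$ is simply connected and acyclic, so it is contractible. Consequently, $L\to M_i^+$ is null-homotopic for some $i$, and $L\to M_i$ lifts to the homotopy fiber $F$ of $M_i\to M_i^+$. The space $F$ is acyclic \cite{hh}. It fibers over the finite complex $M_i$, and the fiber is the loop space of a simply connected finite complex. So, we may assume that $F$ is a $CW$-complex with finite skeleta.

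Let $k\geq\max\{2,\dim L\}$ and move the lift into $F^{(k)}$. The only reduced homology group of $F^{(k)}$ is the free group $H_k$. Its elements are boundaries of cellular $(k+1)$-chains, so they are represented by spheres which are null-homotopic in $F$. Attaching $(k+1)$-cells along a basis, we obtain a finite acyclic complex through which $L\to M_i$ factors up to homotopy.
\end{proof}

We now describe our source of tight maps. Let $E$ be a connected complex, $\Pi\subset E$ a subcomplex, and $p_j:E\to M_j$ finitely many admissible simplicial maps. Put $E_0=\Pi\cup E^{(1)}$. A {\em probe} at $z\in V(E)$ is a quadruple $(R,\varphi,r,C)$ such that:
\begin{itemize}
\item $R$ is a contractible complex and $\varphi:R\to E_0$ is simplicial;
\item $r\in V(R)$ and $\varphi(r)=z$;
\item $C\subset V(R)$ and $\varphi(C)\subset V(\Pi)$;
\item for all $j$ and $a\in V(M_j)$, every component of $(p_j\varphi)^{-1}(a)$ meets $C$.
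\end{itemize}
If $z\in\Pi$, then $R=C=\{z\}$ gives the {\em trivial probe} at $z$.

Suppose a non-empty finite family of probes is chosen at each vertex of $E$. For $S\subset V(\Pi)$, let $\Delta(S)$ be the set of all $z\in V(E)$ such that $\varphi(C)$ meets $S$ for every chosen probe at $z$. Put
$$E_S=E_0\cup E[\Delta(S)],\qquad W_j(S)=\{a\in V(M_j):V(\Pi)\cap p_j^{-1}(a)\subset S\}.$$
A probe at a vertex over $a$ has a point of $C$ over $a$. So, all vertices of $E$ over $W_j(S)$ belong to $\Delta(S)$.

\begin{pro}
Suppose that for every $k$ and all disjoint $S_1,S_2\subset V(\Pi)$ there are disjoint $T_1,T_2\subset V(M_k)$ such that, for $i=1,2$:
\begin{itemize}
\item[(a)] $W_k(S_i)\subset T_i\subset p_k(S_i)$;
\item[(b)] for every local system $\lambda$ on $M_k[T_i]$ there is a local system on $E_{S_i}$ which agrees with $p_k^*\lambda$ over $p_k^{-1}M_k[W_k(S_i)]$.
\end{itemize}
Then there are a complex $\widehat E$ and a linear map $\kappa:\widehat E\to E$ such that all the maps $p_k\kappa$ are tight. They remain tight after any subdivision of $\widehat E$.
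\end{pro}

\begin{proof}
We first replace each simplex $\sigma$ of $E$ by an acyclic polyhedron $\sigma^*$, by induction on $\dim\sigma$. For a subcomplex $L$, write $L^*=\bigcup_{\sigma\subset L}\sigma^*$. If $\sigma\subset E_0$, let $\sigma^*=\sigma$. Otherwise $\dim\sigma\geq2$, so $(\partial\sigma)^*$ is connected. Let $I(\sigma)$ be the set of chosen probes at the vertices of $\sigma$, and put
$$\sigma^*=\bigl(c(\partial\sigma)^*\bigr)^{I(\sigma)}.$$
This is a topological power of the complex from Lemma 2.2, and it contains $(\partial\sigma)^*$ diagonally.

Let $\sigma\not\subset E_0$, and let $\iota=(R,\varphi,r,C)\in I(\sigma)$ be a probe at $z$. Denote by $A\subset\sigma^*$ the $\iota$-th coordinate axis through the diagonal point $z$. For each such pair $(\sigma,\iota)$ we attach the following to $E^*$:
\begin{itemize}
\item the mapping cylinder of $\varphi$, in which $e_x$ denotes the segment joining $x\in V(R)$ to $\varphi(x)$;
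\item the product $A\times R$, along $\{z\}\times R=R$;
\item the cylinder $A\times e_r$, joining the axis $A$ to $A\times\{r\}$, with $\{z\}\times e_r=e_r$;
\item for each $x\in C$, the cone over $A\times\{x\}$ whose apex is $\varphi(x)$ and whose generator through $(z,x)$ is $e_x$.
\end{itemize}
Let $\widehat E$ be the resulting polyhedron. For a simplex $\rho$ of $R$, we regard $A\times\rho$ and the mapping cylinder of $\varphi|\rho$ as lying over $\varphi(\rho)$. Each cone lies over its apex, and $A\times e_r$ lies over $\sigma$. Let $\widehat L$ be the union of $L^*$ and the pieces lying over simplices of $L$.

Extending over one simplex at a time, and pushing the new part into its interior, we find a $PL$ map $\kappa:\widehat E\to E$ which is the identity on $E_0$ and satisfies $\kappa^{-1}(L)=\widehat L$ for every subcomplex $L$. Take any triangulation of $\widehat E$ for which $\kappa$ is linear and the vertices of $\Pi$ are vertices.

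\smallskip
\textit{Claim $1$. The maps $p_j\kappa$ are admissible.}

Let $L=p_j^{-1}(\tau)$, where $\tau$ is a simplex. Then $L$ is contractible. Since all $\sigma^*$ are acyclic, so is $L^*$. The attachments do not change homology because the axes $A$ are acyclic. Hence, $\widehat L$ is acyclic.

By the last condition in the definition of a probe, each vertex of $\varphi^{-1}(L)$ is joined in $\varphi^{-1}(L)$ to a point of $C$. So, the cones kill all loops in the copies of $A$ contained in $\widehat L$. The axes generate $\pi_1\sigma^*$, so all loops in $\sigma^*$ are trivial in $\widehat L$ for $\sigma\subset L$. By van Kampen's theorem, $\pi_1\widehat L$ is generated by loops in $L^{(1)}$, and the boundaries of the $2$-simplices of $L$ are trivial in it. Thus, $\widehat L$ is simply connected, and therefore contractible.

\smallskip
\textit{Claim $2$. Let $S\subset V(\Pi)$ and $N=V(\Pi)\setminus S$. Every local system $\mu$ on $E_S$ agrees over $E_0\setminus N$ with a local system on $\widehat E\setminus N$.}

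We extend $\mu|E_0$ over the sets $\sigma^*$ by induction, enlarging the group when necessary. If $\sigma\subset E_S$, we use $\kappa^*\mu$, which is trivial on $\sigma^*$. Otherwise, there is a probe $\iota\in I(\sigma)$ with $\varphi(C)\subset N$. We select one such probe, extend the system from $(\partial\sigma)^*$ to $c(\partial\sigma)^*$ by Lemma 2.2, and pull it back to $\sigma^*$ by the $\iota$-th projection. The resulting system is trivial on all axes except those of the selected probes.

The system extends over the mapping cylinders, and it is trivial over each $R$ because $R$ is contractible. So, it extends as a product over $A\times e_r$ and $A\times R$. If it is trivial on $A$, then it extends over the cones. If not, then the apexes of the cones belong to $N$, and it extends over the cones with their apexes deleted. This proves Claim 2.

\smallskip
Let $q=p_k\kappa$, and let $\widehat S_1,\widehat S_2\subset V(\widehat E)$ be disjoint. Put $S_i=\widehat S_i\cap V(\Pi)$ and choose $T_i$ by the hypothesis. Since $q_-\widehat S_i\subset W_k(S_i)$ and $p_k(S_i)\subset q_+\widehat S_i$, condition (T1) holds.

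Given $\lambda$, condition (b) and Claim 2 provide a local system on $\widehat E[\widehat S_i]$. Let $Y=q^{-1}M_k[q_-\widehat S_i]$. Our system agrees with $q^*\lambda$ over the graph $Y\cap E^{(1)}$. By Claim 1, $\kappa$ maps $Y$ onto $p_k^{-1}M_k[q_-\widehat S_i]$ by a homotopy equivalence. So, the inclusion of this graph in $Y$ is bijective on components and surjective on fundamental groups. Hence, the two systems agree over $Y$, which is (T2).
\end{proof}

To verify conditions (a) and (b) we need a combinatorial lemma. A {\em grid} is a complex $\Lambda$ with at least two simplicial maps $t_j:\Lambda\to\Theta_j$ onto trees, such that $t_j^{-1}(\Theta')\cap t_k^{-1}(\Theta'')$ is contractible for all $j\neq k$ and all subtrees $\Theta'\subset\Theta_j$, $\Theta''\subset\Theta_k$. The preimage under $t_j$ of a vertex is a {\em $j$-line}, and the preimage of a subtree is a {\em slab}. In particular, every $j$-line meets every $k$-line if $j\neq k$.

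A {\em cut} of a slab $R$ is a set of vertices of $R$ which meets each line meeting $R$. A vertex is {\em trapped by} $S\subset V(\Lambda)$ if $S$ meets every cut of every slab containing that vertex. We say that $S$ contains a line if it contains all vertices of the line.

\begin{lem}
Let $S_1,S_2\subset V(\Lambda)$ be disjoint, and suppose each of them traps some vertex. Then there is a unique index $j$ such that $S_1\cup S_2$ contains a $j$-line lying in one of the two sets. Moreover, if $z_i$ is trapped by $S_i$, $i=1,2$, then each of $S_1,S_2$ contains the $j$-line over some vertex of the segment $[t_jz_1,t_jz_2]$. In particular, $t_jz_1\neq t_jz_2$.
\end{lem}

\begin{proof}
Each $S_i$ contains a line, since otherwise its complement would be a cut of the slab $\Lambda$. Lines with different indices meet, so all lines contained in $S_1$ or $S_2$ have the same index $j$. Give a vertex of $\Theta_j$ the color $i$ if $S_i$ contains its line.

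Every path $P$ from $t_jz_1$ to a vertex of color $2$ contains a vertex of color $1$. Indeed, otherwise the vertices of $R=t_j^{-1}(P)$ outside $S_1$ would form a cut of $R$: no $j$-line of $R$ is contained in $S_1$, and every other line meets the last $j$-line of $R$, which is contained in $S_2$. The same holds with the colors exchanged. So, a colored vertex nearest to $t_jz_2$ has color $2$.

Travel from $t_jz_1$ to $t_jz_2$, and then to that vertex. This path contains a vertex of color $1$, which must lie on $[t_jz_1,t_jz_2]$. By symmetry, this segment also contains a vertex of color $2$.
\end{proof}

\section{Moving points and amalgamating tight maps}

The first proposition will be used to move an open set to a prescribed point.

\begin{pro}
Let $K=F\cup D$ be a connected complex, where $F$ and $D$ are subcomplexes and $D$ is contractible. Let $x\in V(D)$. Then there are tight maps $q_0,\dots,q_3:K'\to K$, which remain tight after any subdivision of $K'$, such that for every $u\in K'$:
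\begin{itemize}
\item[(1)] the four points $q_j(u)$ either coincide or all belong to $D$;
\item[(2)] if $q_0(u)\notin F$, then $q_j(u)=x$ for some $j\in\{1,2,3\}$.
\end{itemize}
\end{pro}

\begin{proof}
For a contractible subcomplex $G\subset D$ containing $x$, let $G^\vee\subset G^3$ be the subcomplex where at least one coordinate equals $x$. Put
$$G^\sharp=\bigl((G\cap F)\times G^3\bigr)\cup(G\times G^\vee)\subset K^4.$$
Let $G_0,\dots,G_3$ be contractible subpolyhedra of $G$, with at least one of $G_1,G_2,G_3$ equal to $G$. Then
$$G^\sharp\cap(G_0\times G_1\times G_2\times G_3)\ \text{ is contractible.}\leqno{(*)}$$
Indeed, $G'=G^\vee\cap(G_1\times G_2\times G_3)$ is a non-empty union of products, all of whose intersections are contractible. So, $G'$ is a deformation retract of $G_1\times G_2\times G_3$, and the set in $(*)$ deformation retracts onto $G_0\times G'$.

Let $E\subset K^4$ be the union of $D^\sharp$ and the diagonal copy of $F$. By $(*)$, the projections $p_0,\dots,p_3:E\to K$ are admissible, and they satisfy (1) and (2). So, it suffices to verify the hypothesis of Proposition 2.3.

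Choose a spanning tree $\Theta$ of $D$. By $(*)$, $\Lambda=\Theta^\sharp$ is a grid, and it has the same vertices as $D^\sharp$. Let $\Pi=\Lambda\cup V(E)$. At every vertex choose the trivial probe. At $z\in V(\Lambda)$ choose also all probes given by a slab containing $z$ and a cut of this slab.

Fix $k$ and disjoint sets $S_1,S_2\subset V(\Pi)$, and put $\Delta_i=\Delta(S_i)$. Then $\Delta_i\subset S_i$, and the vertices of $\Delta_i\cap\Lambda$ are trapped by $S_i$. If both $\Delta_1$ and $\Delta_2$ meet $\Lambda$, let $j$ be the index from Lemma 2.4. Otherwise, let $j=k$. Define $T_i=p_j(\Delta_i)$.

These sets are disjoint. In $D$ this follows from the choice of $j$, and over a vertex outside $D$ there is only one vertex of $E$. Extend a given local system $\lambda$ on $K[T_i]$ over $K^{(1)}$. Since $p_j(\Pi)\subset K^{(1)}$, the system $p_j^*\lambda$ is defined on $E_{S_i}$.

If $j=k$, conditions (a) and (b) are now clear. If $j\neq k$, each of $S_1,S_2$ contains a $j$-line, and this line meets all $k$-lines. Hence, $V(D)\subset p_k(S_i)$ and $W_k(S_i)\cap D=\varnothing$. Since $p_j=p_k$ outside $D^\sharp$, (a) and (b) hold in this case too.
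\end{proof}

For vertices of a connected complex, $d$ denotes the length of a shortest edge path, and $N_r$ denotes the $r$-neighborhood. Two points of the complex are {\em near} if they lie in simplices joined by an edge path of length at most $200$.

\begin{pro}
Let $\pi_j:M_j\to K$, $j=1,2$, be tight. Then there are tight maps $q_j:K'\to M_j$, which remain tight after any subdivision of $K'$, such that $\pi_1q_1(u)$ and $\pi_2q_2(u)$ are near for every $u\in K'$.
\end{pro}

\begin{proof}
Consider the complex
$$B=\bigcup_{\tau\subset K}\pi_1^{-1}(\tau)\times\pi_2^{-1}(\tau).$$
Its projections to $M_1$ and $M_2$ are admissible, because their point-inverses in the topological product are preimages of closed stars in $K$. For each vertex $a$ of $M_1$ or $M_2$, fix $v(a)\in\supp a$. We are going to attach to $B$ a family of large overlapping grids.

Choose a subdivision $\Gamma$ of $K^{(1)}$ and simplicial maps $\theta_j:\Gamma\to M_j$ sending each vertex and each edge of $K$ into its $\pi_j$-preimage. Suppose $v\in V(K)$, $a\in V(M_j)$, and $\{v\}\cup\supp a$ spans a simplex $\tau$. For every such pair, attach to $\Gamma$ at $v$ a subdivided arc $[v,a]$, called a {\em leg}. Extend $\theta_j$ over it as an edge path in $\pi_j^{-1}(\tau)$ ending at $a$. This gives graphs $\Gamma_j\supset\Gamma$ and simplicial maps $\theta_j:\Gamma_j\to M_j$.

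Let $\widetilde\Gamma_j\supset\widetilde\Gamma$ be the universal covers. We call the lifts of the vertices of $K$ {\em nodes}, and measure distances between nodes by counting lifted edges of $K$. For a node $w$, let $\Theta_j(w)\subset\widetilde\Gamma_j$ be the subtree spanned by the nodes within distance $100$ of $w$, together with their legs. Then $\Lambda(w)=\Theta_1(w)\times\Theta_2(w)$ is a grid. Put
$$\Pi=\Bigl(\bigcup_w\Lambda(w)\Bigr)\Big/\pi_1\Gamma,$$
where the action is diagonal. This is a finite complex, and the maps $\theta_j$ induce a simplicial map $\theta:\Pi\to M_1\times M_2$.

For $v\in V(K)$, let $\Pi_v\subset\Pi$ be the union of the products $[v,a]\times[v,b]$ such that $\{v\}\cup\supp a\cup\supp b$ spans a simplex. Here both legs are lifted at the same node. The sets $\Pi_v$ are contractible and pairwise disjoint. Let $\Pi_0$ be their union with the diagonal copy of $\Gamma$. Then $\theta(\Pi_0)\subset B$. In the topological product, the projections of both $\Pi$ and $\Pi_0$ onto $\Gamma_j$ have trees as point-inverses. So, $\Pi_0\subset\Pi$ is a homotopy equivalence over every subcomplex of $\Gamma_j$.

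Let $Y$ be the union of $B$ and the simplices spanned by $\alpha\cup\theta(\alpha)$, where $\alpha$ runs over the simplices of $\Pi_0$. Put $E=Y\cup\Pi$, so that $Y\cap\Pi=\Pi_0$. Extend $\theta$ by the identity on $B$, and let $p_j:E\to M_j$ be the coordinates of $\theta$. The complex $Y$ deformation retracts onto $B$ without changing $\theta$. Therefore, $B\subset E$ is a homotopy equivalence over every subcomplex of $M_j$, and the maps $p_j$ are admissible. By construction, $\pi_1p_1(u)$ and $\pi_2p_2(u)$ are near for all $u\in E$.

We now choose the probes. At the vertices outside $Y$ take the trivial probe. Let $z\in V(Y)$ and $\theta(z)=(a,b)$. Denote by $z^1\in\Pi_{v(a)}$ and $z^2\in\Pi_{v(b)}$ the vertices given by the free ends of the legs leading to $a$ and $b$. There is an edge path $z,(a,b),z^k$ on which $\theta$ is constant. The probes at $z$ are, for $k=1,2$:
\begin{itemize}
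\item this path, with $C$ consisting of its last vertex;
\item this path, followed by a slab of some $\Lambda(w)$ containing a lift of $z^k$, with $C$ a cut of the slab.
\end{itemize}
Up to deck transformations, there are finitely many of them.

It remains to verify (a) and (b) of Proposition 2.3. By symmetry, we do so for $k=1$. Let $S_1,S_2\subset V(\Pi)$ be disjoint, and use the same letters for their lifts. Put $\Delta_i=\Delta(S_i)\cap V(B)$. A vertex $z$ of $Y$ belongs to $\Delta(S_i)$ if and only if $\theta(z)\in\Delta_i$. In that case $z^1,z^2\in S_i$, and their lifts are trapped by $S_i$ in every $\Lambda(w)$ containing them.

For $z=(a,b)\in V(B)$ write $\ell(z)=v(a)$, and put
$$A_i=\ell(\Delta_i),\qquad\Omega=N_{10}(A_1)\cap N_{10}(A_2).$$
Let $v\in\Omega$, and let $w$ be a node over $v$. Lemma 2.4 applies to $\Lambda(w)$, and we call the resulting index $j$ the {\em type} of $v$. Each $S_i$ contains a $j$-line of $\Lambda(w)$ lying over the subtree spanned by the nodes within distance $10$ of $w$ and their legs.

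\smallskip
\textit{Claim $1$. The following statements hold:}
\begin{itemize}
\item[(i)] \textit{if $v,v'\in\Omega$ and $d(v,v')\leq90$, then $v$ and $v'$ have the same type;}
\item[(ii)] \textit{if $a\in p_j(\Delta_1)\cap p_j(\Delta_2)$, then $v(a)\in\Omega$ and $v(a)$ is not of type $j$;}
\item[(iii)] \textit{if $v$ is of type $2$, $a\in V(M_1)$ and $d(v,v(a))\leq100$, then $a\in p_1(S_1)\cap p_1(S_2)$; in particular, $a\notin W_1(S_1)\cup W_1(S_2)$.}
\end{itemize}

For (i), choose nodes $w,w'$ over $v,v'$ at distance at most $90$. If the types were different, the above line of $\Lambda(w)$ in $S_1$ would meet the above line of $\Lambda(w')$ in $S_2$.

For (ii), choose $z_i\in\Delta_i$ with $p_j(z_i)=a$. Then $d(\ell(z_i),v(a))\leq1$. The vertices $z_1^j,z_2^j\in\Pi_{v(a)}$ have the same $j$-th coordinate, so Lemma 2.4 excludes the type $j$.

For (iii), each $2$-line of $\Lambda(w)$ contains a vertex whose first coordinate is the free end of a lift of $[v(a),a]$. This proves Claim 1.

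\smallskip
Let $\delta(x)$ be the distance from $x\in V(K)$ to the set of vertices of type $2$, with $\delta=\infty$ if there are none. By (i),
\begin{equation}
x\in\Omega\quad\text{implies}\quad\delta(x)=0\ \text{ or }\ \delta(x)>90.
\end{equation}
We shall work in $M_2$ where $\delta$ is small, and in $M_1$ elsewhere. Define
\begin{align*}
H_i&=\{x\in N_5(A_i):20\leq\delta(x)\leq50\},\\
S_i'&=p_2\{z\in\Delta_i:\delta(\ell z)\leq40\}\cup\{b\in V(M_2):\supp b\cap H_i\neq\varnothing\}.
\end{align*}
The supports of all vertices of $S_i'$ lie in $N_6(A_i)\cap\{\delta\leq51\}$.

The sets $S_1',S_2'$ are disjoint. Indeed, a common vertex $b$ would have $\delta(v(b))=0$ by (3.1). Then $\supp b$ would miss $H_1\cup H_2$, so $b\in p_2(\Delta_1)\cap p_2(\Delta_2)$, contrary to (ii). Since $\pi_2$ is tight, there are disjoint sets $U_1,U_2\subset V(K)$ satisfying (T2) for $S_1',S_2'$, with
$$H_i\subset(\pi_2)_-S_i'\subset U_i\subset N_6(A_i)\cap\{\delta\leq51\}.$$
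Finally, put
$$T_i=\{a\in V(M_1):\supp a\subset U_i\}\cup p_1\{z\in\Delta_i:\delta(\ell z)\geq30\}.$$

\textit{Claim $2$. The sets $T_1,T_2$ are disjoint and satisfy} (a).

Suppose $a\in T_1\cap T_2$. Then $v(a)\in\Omega$. If $\delta(v(a))=0$, then $\supp a\subset U_1\cap U_2$, which is impossible. Otherwise, $v(a)$ is of type $1$ and $\delta(v(a))>90$. So, $a\in p_1(\Delta_1)\cap p_1(\Delta_2)$, contrary to (ii).

The first part of $T_i$ lies in $p_1(S_i)$ by (iii). So does the second part, because $z^1\in S_i$ for $z\in\Delta_i$. If $a\in W_1(S_i)$, then $\delta(v(a))>100$ by (iii), and all vertices of $B$ over $a$ are in $\Delta_i$. Hence, $a\in T_i$.

\smallskip
\textit{Claim $3$. The sets $T_i$ satisfy} (b).

Let $\lambda$ be a local system on $M_1[T_i]$. This complex contains $\pi_1^{-1}K[U_i]$. Since $\pi_1$ is admissible, the restriction of $\lambda$ to $\pi_1^{-1}K[U_i]$ is isomorphic to $\pi_1^*\lambda_0$ for a local system $\lambda_0$ on $K[U_i]$. By (T2), there is a local system $\lambda_2$ on $M_2[S_i']$ which agrees with $\pi_2^*\lambda_0$ over $\pi_2^{-1}K[H_i]$. Enlarge the group of $\lambda$ to that of $\lambda_2$, and extend $\lambda$ over $M_1^{(1)}$ and $\lambda_2$ over $M_2^{(1)}$.

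By a {\em piece} we mean either a simplex of $Y$ with all vertices in $\Delta(S_i)$, or a set $\Pi_v$ meeting such a simplex. Every piece has a vertex whose $\theta$-image is some $z\in\Delta_i$. For any such $z$, the supports of the $p_1$- and $p_2$-images of all vertices of the piece lie in $N_2(\ell z)$. Call the piece {\em inner} if $z$ can be chosen with $\delta(\ell z)\leq35$, and {\em outer} otherwise. Let $Y_{\rm in}$ and $Y_{\rm out}$ be the unions of the inner and the outer pieces.

The map $p_2$ sends the inner simplices into $M_2[S_i']$, and $p_1$ sends the outer simplices into $M_1[T_i]$. Both maps send every $\Pi_v$ into the $1$-skeleton. So, $p_2^*\lambda_2$ is defined on $Y_{\rm in}$, and $p_1^*\lambda$ is defined on $Y_{\rm out}$.

For a simplex of $Y_{\rm in}\cap Y_{\rm out}$, all the supports lie in $N_2(A_i)\cap\{34\leq\delta\leq37\}\subset H_i$. Hence, $\pi_1p_1$ and $\pi_2p_2$ map it into a common simplex of $K[H_i]$. These two maps of $Y_{\rm in}\cap Y_{\rm out}$ are therefore homotopic in $K[H_i]$. Consequently, $p_1^*\lambda$ and $p_2^*\lambda_2$ are isomorphic on $Y_{\rm in}\cap Y_{\rm out}$, and we glue them together.

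Extend the glued system trivially over the remaining sets $\Pi_v$, and then over the remaining vertices and edges of $\Pi_0$. It extends over $\Pi$, because $\Pi_0$ is a deformation retract of $\Pi$. Adding the remaining vertices and edges of $E$, we obtain a local system on $E_{S_i}$.

The complex $p_1^{-1}M_1[W_1(S_i)]$ deformation retracts onto its intersection with $B$. By (iii), this intersection consists of outer pieces, on which our system is $p_1^*\lambda$. This proves Claim 3.

\smallskip
Proposition 2.3 now provides the required maps $q_j=p_j\kappa$.
\end{proof}

\section{Construction of homogeneous $ANR$-compacta}

\textit{Proof of Theorem $1.1$.}
Let $\Sigma_1,\Sigma_2$ be two disks. Triangulate each of them using three concentric polygons, the outermost being the boundary $\gamma_i$, so that only the innermost polygon is joined to the center. Let $K_1$ be obtained from $L\sqcup\Sigma_1\sqcup\Sigma_2$ by identifying both centers with a vertex $o$ of $L$.

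We construct complexes $K_n$, with metrics $d_n\leq1$, and tight maps $b_n:K_{n+1}\to K_n$. Write $b_{m,n}:K_n\to K_m$ for their compositions. At each step we may also choose finitely many other tight maps from $K_{n+1}$ to earlier complexes. These are organized into {\em chains} $g_i:K_{n_{i+1}}\to K_{n_i}$, where $n_0<n_1<\cdots$. There are three kinds of steps.

\begin{itemize}
\item[(A)] Form $K_n^+$ by attaching an $n$-simplex at each vertex of $K_n$. Proposition 3.2, applied to two copies of the identity of $K_n^+$, gives a tight map $K_{n+1}\to K_n^+$. Let $b_n$ be its composition with $K_n^+\to K_n$.
\item[(B)] Let $2\leq m\leq n$ and $v\in V(K_m)$. Let $D$ be the preimage under $b_{m,n}$ of the closed star of $v$, and $F$ the preimage of the complement of its open star. Apply Proposition 3.1 to $K_n=F\cup D$ and a vertex $x\in D$. Put $K_{n+1}=K'$ and $b_n=q_0$. Start three chains with $n_0=n$, $n_1=n+1$ and $g_0=q_1,q_2,q_3$, respectively.
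\item[(C)] Let $g_i$ be the last map of an existing chain. Apply Proposition 3.2 to $g_i$ and $b_{n_i,n}$. We obtain $K_{n+1}$ with tight maps $g_{i+1}:K_{n+1}\to K_{n_{i+1}}$ and $b_n:K_{n+1}\to K_n$. Put $n_{i+2}=n+1$. Then $g_ig_{i+1}$ and $b_{n_i,n_{i+2}}$ are near at every point.
\end{itemize}

By a {\em composite} we mean any composition of the chosen maps, including an identity. There are finitely many composites with a given domain $K_n$, and all of them are known once $K_n$ is constructed. So, subdividing each new complex at once, we arrange that for $n\geq2$:
\begin{equation}
\parbox{0.8\textwidth}{every composite with domain $K_n$ sends near points to points at distance less than $2^{-n}$.}
\end{equation}

We schedule the steps so that (A) occurs infinitely often and every chain is continued infinitely often. We also require the following. For all $2\leq m\leq k$, every $v\in V(K_m)$, and every vertex $x_0\in V(K_k)$ over the closed star of $v$, step (B) is performed for $(m,v)$ at infinitely many $n$ with a vertex $x\in b_{k,n}^{-1}(x_0)$. This is possible because there are countably many requirements.

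Let $X=\varprojlim(K_n,b_n)$, with projections $P_n$, and metric
$$\varrho(y,w)=\sup_n2^{-n}d_n(P_ny,P_nw).$$
The maps $P_n$ are onto. By (4.1), $\varrho(y,w)\leq2^{-n}$ whenever $n\geq2$ and $P_ny,P_nw$ are near.

\smallskip
\textit{Claim $1$. $X$ is an infinite-dimensional $ANR$ homotopy equivalent to $L$.}

Since $b_n$ is admissible, there is a map $\sigma_n:K_n\to K_{n+1}$ with $\sigma_n(\tau)\subset b_n^{-1}(\tau)$ for every simplex $\tau$. There is also a homotopy from the identity to $\sigma_nb_n$ which preserves all the sets $b_n^{-1}(\tau)$. At a step (A), let $L_n\subset K_{n+1}$ be the preimage of the subcomplex $K_n\subset K_n^+$. The map $L_n\to K_n$ is admissible, so we can and do choose $\sigma_n$ with values in $L_n$.

By (4.1), the maps $b_{m,l}\sigma_{l-1}\cdots\sigma_n$ converge uniformly as $l\to\infty$. Their limits define $s_n:K_n\to X$ such that $s_n=s_{n+1}\sigma_n$ and $P_ns_n$ maps every simplex into itself.

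The above homotopies give homotopies from $s_nP_n$ to $s_{n+1}P_{n+1}$. Each track projects into a simplex of $K_n$, so its diameter is at most $2^{-n}$ for $n\geq2$. Concatenating, we obtain a $2^{1-n}$-homotopy from $s_nP_n$ to $\id_X$. Thus, $X$ is $\varepsilon$-dominated by a polyhedron for every $\varepsilon>0$, and $X$ is an $ANR$ by Hanner's theorem \cite{ha}. Moreover, $P_1$ is a homotopy equivalence with inverse $s_1$.

For each simplex $\tau$ of $K_n$, the map $P_ns_n$ has degree one on $(\tau,\partial\tau)$. So, $P_n^{-1}(\tau)\to\tau$ is essential, and $\dim X\geq\dim K_n$. The steps (A) make these dimensions unbounded.

\smallskip
\textit{Claim $2$. Every chain determines a homeomorphism $h$ of $X$ such that $P_mh$ is within $2^{1-n_0}$ of $b_{m,n_0}g_0P_{n_1}$ for all $m\leq n_0$.}

Let $c$ be a composite with domain $K_{n_i}$. Consider the two maps
$$c\,g_iP_{n_{i+1}}\qquad\text{and}\qquad c\,b_{n_i,n_{i+2}}g_{i+2}P_{n_{i+3}}.$$
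By (4.1), they are within $2^{-n_{i+1}}$ and $2^{-n_i}$, respectively, of $c\,g_ig_{i+1}g_{i+2}P_{n_{i+3}}$. Hence, the maps $b_{m,n_i}g_iP_{n_{i+1}}$ converge uniformly along the even indices $i$, and also along the odd ones. The limits define maps $h,h':X\to X$.

Summing the errors, we find that $cP_{n_i}h$ is within $2^{1-n_i}$ of $c\,g_iP_{n_{i+1}}$ for even $i$. The same holds for $h'$ and odd $i$. So, for large even $i$, the map $P_mhh'$ is arbitrarily close to $b_{m,n_i}g_ig_{i+1}P_{n_{i+2}}$, and hence to $P_m$. Thus, $hh'=\id_X$. Similarly, $h'h=\id_X$.

\smallskip
\textit{Claim $3$. For every $\varepsilon>0$ there is $\delta(\varepsilon)\in(0,\varepsilon)$ with the following property. If $\varrho(y,w)<\delta(\varepsilon)$ and $\eta>0$, then some homeomorphism $h$ of $X$ satisfies $\varrho(h,\id_X)<\varepsilon$ and $\varrho(hy,w)<\eta$.}

Choose $m\geq2$ with $2^{2-m}<\varepsilon$. Let $\delta(\varepsilon)<\varepsilon$ be a Lebesgue number for the cover of $X$ by the preimages of the open stars of $K_m$. Then $P_my$ and $P_mw$ lie in the open star of some vertex $v$.

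Take $k\geq m$ with $2^{2-k}<\eta$, and a vertex $x_0$ of the smallest simplex containing $P_kw$. At some $n\geq k$, step (B) was performed for $(m,v)$ and a vertex $x$ over $x_0$. Since $P_ny\notin F$, Proposition 3.1(2) gives $q_jP_{n+1}(y)=x$ for some $j\geq1$. Let $h$ be the homeomorphism determined by the chain starting with $q_j$. By Claim 2 and (4.1),
$$\varrho(hy,w)\leq2^{1-n}+2^{-k}<\eta.$$
By Proposition 3.1(1), $b_{m,n}q_jP_{n+1}$ and $P_m$ are near at every point. So, $\varrho(h,\id_X)\leq2^{1-n}+2^{-m}<\varepsilon$.

\smallskip
\textit{Claim $4$. $X$ is homogeneous.}

We use the usual back-and-forth argument. Give the homeomorphism group of $X$ the complete metric $\widehat\varrho(f,g)=\varrho(f,g)+\varrho(f^{-1},g^{-1})$. For a homeomorphism $f$, choose $\varepsilon_n(f)<2^{-n}$ such that $\varrho(h,\id_X)<\varepsilon_n(f)$ implies $\widehat\varrho(hf,f)<2^{-n}$.

Put $f_0=f_0'=\id_X$, and let $\varrho(y,w)<\delta(\varepsilon_0(f_0))$. Suppose $f_n,f_n'$ satisfy
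$$\varrho(f_ny,f_n'w)<\delta(\varepsilon_n(f_n)).$$
By Claim 3, there is $f_{n+1}$ with $\widehat\varrho(f_{n+1},f_n)<2^{-n}$ and $\varrho(f_{n+1}y,f_n'w)<\delta(\varepsilon_n(f_n'))$. Applying Claim 3 again, we find $f_{n+1}'$ with $\widehat\varrho(f_{n+1}',f_n')<2^{-n}$ such that the displayed inequality holds for $n+1$.

Both sequences converge to homeomorphisms $f,f'$ with $fy=f'w$. So, all orbits of the homeomorphism group are open. Since $X$ is connected, there is only one orbit.

\smallskip
\textit{Claim $5$. Every point $y\in X$ is a $Z$-set.}

Let $\varepsilon>0$, and choose a step (A) with $n\geq2$ and $2^{-n}<\delta(\varepsilon)$. The open set $U=X\setminus P_{n+1}^{-1}(L_n)$ meets the $P_n$-preimage of every vertex of $K_n$. So, it contains a point at distance less than $\delta(\varepsilon)$ from $y$. By Claim 3, $h(y)\in U$ for a homeomorphism $h$ with $\varrho(h,\id_X)<\varepsilon$. The image of $s_n$ misses $U$. Hence, $h^{-1}s_nP_n$ maps $X$ into $X\setminus\{y\}$, and it is $2\varepsilon$-close to the identity.

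\smallskip
\textit{Claim $6$. The maps $s_1|\Sigma_1$ and $s_1|\Sigma_2$ cannot be approximated arbitrarily closely by maps with disjoint images.}

Let $R_i\subset\Sigma_i$ be the closed annulus between the two outer polygons, and $R_i'\supset R_i$ the closed annulus between the outermost and the innermost ones. Suppose $f_i:\Sigma_i\to X$ are close approximations with disjoint images. Since $P_1s_1$ preserves simplices, we may assume that $P_1f_i|\gamma_i$ is a loop in $R_i$ homotopic to $\gamma_i$. We may also assume that $P_1f_i(\Sigma_i)$ misses $R_{3-i}'$.

Let $S_i\subset V(K_n)$ consist of the vertices of all simplices meeting $P_nf_i(\Sigma_i)$, together with all vertices whose support in $K_1$ meets $V(R_i)$. The latter vertices lie over $R_i'$. So, by (4.1), $S_1$ and $S_2$ are disjoint for large $n$. The map $b_{1,n}$ is tight by Lemma 2.1, and $V(R_i)\subset(b_{1,n})_-S_i$. Let $T_1,T_2\subset V(K_1)$ be the disjoint sets provided by tightness. One of them, say $T_1$, does not contain $o$.

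There is a local system $\lambda$ on $K_1\setminus\{o\}$, with group $\mathbb Z$, having non-trivial holonomy along $\gamma_1$. By (T2), some local system on $K_n[S_1]$ agrees with $b_{1,n}^*\lambda$ over $b_{1,n}^{-1}(R_1)$. Its holonomy along the loop $P_nf_1|\gamma_1$ is therefore non-trivial. But this loop bounds the singular disk $P_nf_1$ in $K_n[S_1]$, a contradiction.

This proves Claim 6 and completes the proof of Theorem 1.1. \hfill$\Box$

\medskip
\textit{Proof of Corollary $1.2$.} If $L$ is a point, the space $X$ from Theorem 1.1 is a contractible $ANR$, and hence an $AR$. It is not homeomorphic to $Q$, because $Q$ has the disjoint disks property. \hfill$\Box$

\end{document}
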